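\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{{\mathbb{T}^d}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Vh}{\mathbb{V}_h}
\newcommand{\Bh}{\mathcal{B}_h}
\newcommand{\Lh}{\mathcal{L}_h}
\newcommand{\pb}{\overline{p}}
\newcommand{\Y}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title[Compressible Navier--Stokes equations via material points]{Convergence of a material point method to global weak solutions of the compressible Navier--Stokes equations with arbitrary anisotropy}
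\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a fully discrete material point (particle-in-cell) method for the isentropic compressible Navier--Stokes equations on the torus. The pressure is $\rho^\gamma$, with $\gamma\geq 9/5$ in three dimensions and $\gamma>3/2$ in two. For every initial datum of finite energy, vacuum included, the method converges up to subsequences to a global weak solution. This holds almost surely with respect to the initial sampling of the particles, under algebraic relations between the mesh size, the time step and the number of particles. The viscous stress may be given by any constant, symmetric and coercive tensor. In particular, global weak solutions exist with no smallness condition on the anisotropy. The proof rests on transport identities which hold exactly at the particle level, on estimates for the convolution of the particle pressure with the Morse potential, and on the square integrability of the oscillations of the pressure.
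\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The density $\rho$ and the velocity $u$ of a viscous isentropic gas obey the Navier--Stokes equations
\begin{equation}\label{eq:NS}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma=\dv(\A\nabla u),
\end{equation}
which we pose on $\T=\R^d/\Z^d$, $d\in\{2,3\}$. The viscosity $\A$ is a linear map on matrices. It is called \emph{isotropic} if $\A\nabla u=\nu_1(\nabla u+\nabla u^T)+\nu_2(\dv u)I$. There are at least three reasons for replacing the gas by finitely many \emph{moving masses}.
\begin{itemize}
\item[(i)] \textbf{Simulation}. In Harlow's particle-in-cell method \cite{harlow}, in the FLIP method \cite{flip} and in the material point method \cite{sulsky}, particles carry the fluid and a fixed grid is used to compute the forces. These methods are widely used for flows with large deformations.
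\item[(ii)] \textbf{Transport without numerical diffusion}. Particles conserve the mass and keep the density nonnegative with no need for upwinding. One may hope that they also respect the \emph{renormalised} forms of the continuity equation, on which the theory of \eqref{eq:NS} is built.
\item[(iii)] \textbf{Construction of solutions}. A scheme whose convergence is proved without assuming that a solution exists yields an existence theorem.
\end{itemize}

For large data and $d\geq2$, the solutions of \eqref{eq:NS} that are known to exist for all times are weak solutions. In the isotropic case they were constructed by Lions \cite{lions}, for $\gamma\geq9/5$ if $d=3$, and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} for $\gamma>3/2$. Karper \cite{karper} proved that an Eulerian upwind scheme converges to such solutions when $\gamma>3$. For smaller exponents, a broad convergence theory for Eulerian schemes is based on measure-valued solutions and on weak--strong uniqueness \cite{FLMS}.

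Less is known about Lagrangian methods. In one dimension they converge also for discontinuous data \cite{zarnowski_hoff}. In several dimensions, the results on smoothed particle hydrodynamics and related particle systems either keep the interaction range fixed \cite{evers}, or compare the particles with a given regular solution \cite{oelschlaeger,franz_wendland,correa_olivera}; see also the recent work \cite{GSW} on rates of convergence for nonlinear pressures. For the material point method, the quadrature errors are analysed in \cite{steffen}. We know of no proof that a particle method converges to global weak solutions of \eqref{eq:NS} in more than one dimension.

When $\A$ is \emph{anisotropic}, as in geophysical models with different horizontal and vertical viscosities, the existence of weak solutions is itself a well-known problem. Bresch and Jabin \cite{bresch_jabin} solved it for small perturbations of an isotropic tensor, with $\gamma>2+\sqrt{10}/2$ if $d=3$. Bresch and Burtea introduced a different argument for the Stokes system without inertia \cite{BB1} and for stationary flows \cite{BB2}. It relies on a square integrable pressure, which the known estimates do not provide for \eqref{eq:NS}. The evolution problem with large data and large anisotropy is left open in these works, and to our knowledge it has remained so.

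A particle-in-cell method has a mesh size $h$, a time step $\tau$ and a number of particles $N$. It is useful to distinguish
\begin{itemize}
\item[(i)] the \emph{many-particle limit} $N\to\infty$ on a fixed grid;
\item[(ii)] the \emph{grid limit} $h,\tau\to0$, with the density transported exactly;
\item[(iii)] the \emph{joint limit}, in which the three parameters move together.
\end{itemize}
A stability estimate for (i) costs the exponential of a negative power of $h$, since the velocity is only bounded in $L^2_tH^1_x$. In (ii), Lions' compactness argument breaks down even for isotropic fluids. That argument uses a pointwise relation between the oscillations of $\dv u$ and those of the pressure. A grid only sees averages of the pressure, so the relation becomes nonlocal. Anisotropy has the same effect, and this is why the two problems above can be treated together.

Our starting point is the work of Di Francesco, Iorio and Schmidtchen \cite{DIS} on the one-dimensional porous medium equation. They give each element of mass $m$ its own density $R_i=m/V_i$, where $V_i$ is the volume of the element, and they move the elements with a velocity field $w$ defined on the whole line. Every functional $\sum_iV_i\varphi(R_i)$ then obeys the same identity as in the continuum, with no error term \cite[Lemma 3.3]{DIS}. The estimates leading to compactness are proved for the convolution of the discrete density with the Morse potential $e^{-|x|}$. We carry this idea over to \eqref{eq:NS}. After an interpolation in time, the particles of the material point method satisfy
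\begin{equation}\label{eq:idea}
\dot x_i=w(t,x_i),\qquad \dot V_i=V_i\,\dv w(t,x_i),\qquad R_i=m/V_i .
\end{equation}
Thus the pressure measure $\Pi=\sum_iV_iR_i^\gamma\delta_{x_i}$ solves the continuum pressure equation exactly. Its convolution with the Morse potential is transported up to a controlled error, and it provides all our nonlinear test functions.

\medskip
We obtain two results.
\begin{enumerate}
\item \textbf{Joint limit for all data of finite energy.} Let $\gamma\geq9/5$ if $d=3$ and $\gamma>3/2$ if $d=2$. Sample the particles independently from the initial density, and let $\tau\leq h^{2d+4}$ and $N\geq h^{-3d-5}\tau^{-2}$. Then, almost surely and up to subsequences, the scheme \eqref{eq:grid}--\eqref{eq:update} converges to a global weak solution of \eqref{eq:NS}, and the density converges strongly. This is Theorem \ref{thm:main}. The scheme contains no artificial pressure and no artificial mass diffusion.
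\item \textbf{Global weak solutions for arbitrary anisotropy.} The theorem holds for every constant, symmetric and coercive $\A$. Hence \eqref{eq:NS} has a global weak solution for each such $\A$ in the same range of $\gamma$, see Corollary \ref{cor:existence}.
\end{enumerate}

The proof uses the effective viscous flux method of Lions \cite{lions}. As in \cite{BB1,BB2}, we identify the limit pressure $\pb$ by showing that the integral of $\pb^{1/\gamma}$ does not exceed the initial mass. The main new point is that this argument only needs the \emph{oscillations} of the pressure to be square integrable, in the sense of Young measures, and that they are. This estimate is in the spirit of Feireisl's bound on the oscillation defect measure \cite{feireisl}. The exponential loss in the limit (i) is avoided by a covering argument of the kind used for uniform laws of large numbers.

Let us state the limits of the result. We treat one version of the method, with a consistent mass matrix, staggered splines, and a viscous term integrated on the grid. The conditions on $\tau$ and $N$ are algebraic, but far more restrictive than those used in computations. The range $3/2<\gamma<9/5$ in three dimensions is not covered. Subsequences are needed because no uniqueness theorem is available for weak solutions.

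\medskip
The material is arranged as follows.
\begin{itemize}
\item Section \ref{sec:prelim} contains the notion of solution, the grid, and some facts on weak limits.
\item In Section \ref{sec:scheme} we define the scheme and derive its energy inequality and its exact transport identities.
\item In Section \ref{sec:many} we show that the particle volumes do not overfill the cells (Proposition \ref{prop:jensen}), and we improve the integrability of the pressure (Proposition \ref{prop:integrability}).
\item In Section \ref{sec:joint} we state and prove the main theorem. The estimates on splines are proved in Appendix \ref{app}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_q$ for the norm of $L^q(\T)$, and $\Omega_T=(0,T)\times\T$. A double integral without a domain is taken over $\Omega_T$.

\subsection{Weak solutions}

The map $\A$ is constant and symmetric, and for some $\nu>0$
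\begin{equation}\label{eq:coercive}
\mathfrak a(\phi,\phi)\geq\nu\|\nabla\phi\|_2^2\quad\text{for all }\phi\in H^1(\T;\R^d),\qquad\text{where }\ \mathfrak a(\phi,\psi)=\int_\T\A\nabla\phi:\nabla\psi\,dx .
\end{equation}
We assume throughout that
\begin{equation}\label{eq:gamma}
\gamma\geq9/5\ \text{ if }d=3,\qquad\gamma>3/2\ \text{ if }d=2 .
\end{equation}
If $d=3$ we set $\theta=1/9$ and $s=6$. If $d=2$ we set $\theta=1/3$ and fix $s\in[6,\infty)$ with $1/\gamma+2/s\leq2/3$. In both cases
\begin{equation}\label{eq:exponents}
\frac1\gamma+\frac2s+\theta\leq1,\qquad\gamma(1+\theta)\geq2,\qquad\frac12-\frac1d\leq\frac1s\leq\frac12-\theta,\qquad\theta<\frac1d .
\end{equation}
We also set $q_0=2\gamma/(\gamma-1)$ and $r_0=2/(1+\theta)$. Then $1/q_0\geq1/s+\theta/2$, and therefore
\begin{equation}\label{eq:embeddings}
2<q_0<s,\qquad H^1\subset L^s,\qquad W^{1,r_0}\subset L^{q_0}.
\end{equation}
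The initial data are Borel functions $\rho_0\geq0$ and $u_0$ with
\begin{equation}\label{eq:data}
\int_\T\rho_0\,dx=1,\qquad E_0=\int_\T\Big(\frac12\rho_0|u_0|^2+\frac{\rho_0^\gamma}{\gamma-1}\Big)dx<\infty .
\end{equation}
The normalisation of the mass only serves to simplify the notation.

\begin{defn}[Weak solutions to \eqref{eq:NS}]\label{def:weak}
A pair $(\rho,u)$ with $0\leq\rho\in L^\infty(0,\infty;L^\gamma)$ and $u\in L^2_{\rm loc}([0,\infty);H^1)$ is a \emph{global weak solution} if
\begin{gather}
\int_0^\infty\!\!\int_\T\rho(\partial_t\zeta+u\cdot\nabla\zeta)\,dx\,dt+\int_\T\rho_0\zeta(0)\,dx=0,\label{eq:weak_mass}\\
\int_0^\infty\!\!\int_\T\big(\rho u\cdot(\partial_t\Phi+u\cdot\nabla\Phi)+\rho^\gamma\dv\Phi-\A\nabla u:\nabla\Phi\big)dx\,dt+\int_\T\rho_0u_0\cdot\Phi(0)\,dx=0\label{eq:weak_mom}
\end{gather}
for all smooth $\zeta$ and $\Phi$ with compact support in $[0,\infty)\times\T$, and if for a.e.\ $t>0$
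\begin{equation}\label{eq:weak_energy}
\int_\T\Big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}\Big)(t)\,dx+\int_0^t\mathfrak a(u,u)\,dt'\leq E_0 .
\end{equation}
\end{defn}

\subsection{The grid}\label{subsec:grid}

Let $1/h\geq4$ be an integer. The nodes are the points $a\in h\Z^d/\Z^d$, and the \emph{cells} are the cubes $K_a=a+h[-\frac12,\frac12)^d$. For a finite measure $f$ and a function $\phi$, both possibly vector-valued, we define the piecewise constant functions
\[
[f]=h^{-d}f(K_a),\qquad\phi^\sharp=\sup_{K_a}|\phi|\qquad\text{on }K_a,
\]
and the norms $\|f\|_{h,q}=\|\,[|f|]\,\|_q$. If $f$ is a function, then $\|f\|_{h,q}\leq\|f\|_q$. Integrals against measures will be estimated by
\begin{equation}\label{eq:sharp}
\int|\phi|\,d|f|\leq\int_\T\phi^\sharp\,[|f|]\,dx .
\end{equation}

Let $B_\ell$ be the convolution of $\ell+1$ copies of $\mathbf 1_{[-1/2,1/2]}$, that is, the centred B-spline of degree $\ell$. We set, with periodic extension,
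\[
S_a(x)=\prod_{k=1}^dB_2\Big(\frac{x_k-a_k}h\Big),\qquad S_a^j(x)=B_3\Big(\frac{x_j-a_j}h-\frac12\Big)\prod_{k\neq j}B_2\Big(\frac{x_k-a_k}h\Big).
\]
The function $S^j_a$ is centred at $a^j=a+he_j/2$. The velocity space $\Vh$ consists of the fields $\phi$ with components $\phi_j=\sum_ac_a^jS_a^j$. This is the spline version \cite{buffa} of the staggered grid of Harlow and Welch \cite{harlow_welch}. The space $\Vh$ contains the constants, and its elements belong to $W^{2,\infty}$ and are polynomials on each cell. For a smooth field $\Phi$, a smooth function $\zeta$ and $\phi\in\Vh$, we define $I_h\Phi,\phi^\zeta\in\Vh$ by
\[
(I_h\Phi)_j=\sum_a\Phi_j(a^j)S_a^j,\qquad(\phi^\zeta)_j=\sum_a\zeta(a^j)c_a^jS_a^j .
\]

Now let $f$ be a scalar measure, or the divergence of a vector measure, so that it acts on $C^1$ functions. We set
\[
\sigma_hf=\sum_af_aS_a,\qquad f_a=h^{-d}\int S_a\,df .
\]
The operator $\sigma_h$ is symmetric. Since $S_a\geq2^{-d}$ on $K_a$, we have
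\begin{equation}\label{eq:sigma}
\sigma_hf\geq4^{-d}[f]\qquad\text{if }f\geq0 .
\end{equation}
The divergence of an element of $\Vh$ is a combination of the functions $S_a\in C^1$. We may therefore define $\Lh f$ as the element of $\Vh$ with zero mean such that
\begin{equation}\label{eq:Lh}
\mathfrak a(\Lh f,\phi)=\int\dv\phi\,df\qquad\text{for all }\phi\in\Vh .
\end{equation}

\begin{lem}\label{lem:splines}
The following estimates hold with constants independent of $h$.
\begin{itemize}
\item[(a)] Let $\phi\in\Vh$, $1\leq q\leq\infty$ and $0\leq l\leq k\leq2$. On each cell $K$,
\[
\|\nabla^k\phi\|_{L^\infty(K)}\leq Ch^{l-k-d/q}\|\nabla^l\phi\|_{L^q(K)} .
\]
In particular $\|\phi^\sharp\|_q\leq C\|\phi\|_q$ and $\|(\nabla\phi)^\sharp\|_q\leq C\|\nabla\phi\|_q$.
\item[(b)] We have $\|\Phi-I_h\Phi\|_{W^{1,\infty}}\leq Ch\|\Phi\|_{C^2}$. For $\phi\in\Vh$ and $1\leq q\leq\infty$,
\[
\|\phi^\zeta\|_q\leq C\|\zeta\|_\infty\|\phi\|_q,\qquad\big\|\big(\nabla(\zeta\phi-\phi^\zeta)\big)^\sharp\big\|_q\leq Ch\|\zeta\|_{C^2}\|\phi\|_{W^{1,q}} .
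\]
\item[(c)] There is a linear operator $\Bh$ with values in $\Vh$ such that $\dv\Bh f=\sigma_hf-\int df$. Both $\Bh f$ and $\Lh f$ depend only on the numbers $f_a$. For $\mathcal T\in\{\Bh,\Lh\}$, $1<q<\infty$, and measures $f$ and $F$,
\[
\|\mathcal Tf\|_{W^{1,q}}\leq C\|f\|_{h,q},\qquad\|\mathcal T\dv F\|_q\leq C\|F\|_{h,q},\qquad\|\mathcal Tf\|_2\leq C\|[f]\|_{H^{-1}}+Ch\|f\|_{h,2}.
\]
\end{itemize}
\end{lem}

The proof is given in Appendix \ref{app}.

\subsection{Morse potential}

Let $W(x)=c_de^{-|x|}$ have unit integral on $\R^d$, and let $W_h=h^{-d}W(\cdot/h)$. Functions and measures on $\T$ are extended periodically before they are convolved with $W_h$. We shall use that
\begin{equation}\label{eq:morse}
|\nabla W_h|\leq W_h/h,\qquad W_h(x)\leq e^{|x-y|/h}W_h(y),\qquad W_h\leq2^dW_{2h}.
\end{equation}
The first two inequalities have no analogue for kernels with compact support.

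\subsection{Weak limits}\label{subsec:weak}

Sequences are indexed by $h\to0$, and the index is usually omitted. A bar denotes a limit in the sense of distributions. If a sequence of measures $f$ has bounded total variation, then $f$ and $[f]$ have the same limits. In particular, if $[|f|]$ is bounded in $L^q(\Omega_T)$ for some $q>1$, then $\overline f$ is a function and $|\overline f|\leq\overline{[|f|]}$.

We use the fundamental theorem on Young measures \cite{ball} in the following form. A sequence $Z$ of vector-valued functions which is bounded in $L^1(\Omega_T)$ generates, along a subsequence, a family of probability measures indexed by $(t,x)$. For a continuous function $F$, let $\Y{F(Z)}(t,x)$ be the corresponding average of $F$. If $F(Z)$ is equi-integrable, then $\overline{F(Z)}=\Y{F(Z)}$. If $F\geq0$, then $\iint\Y{F(Z)}\leq\liminf\iint F(Z)$.

\begin{lem}[Products]\label{lem:product}
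Let $1<r<\infty$ with $1/r+1/s<1$. Let $f(t)$ be a sequence of measures such that $\|f(t)\|_{h,r}\leq C$ and $f(t)\to\overline f(t)$ in $\mathcal D'(\T)$ for a.e.\ $t$. Let $\omega$ be a sequence of functions, Lipschitz in $x$, with limit $\overline\omega$ and with $\|\omega^\sharp\|_s+\|(\nabla\omega)^\sharp\|_2$ bounded in $L^2(0,T)$. Then
\[
\iint\zeta\omega\,df\,dt\to\iint\zeta\,\overline\omega\,\overline f\,dx\,dt\qquad\text{for all }\zeta\in C^\infty([0,T]\times\T).
\]
\end{lem}

\begin{proof}
Replacing $\omega$ by $\zeta\omega$, we may take $\zeta=1$. The oscillation of $\omega$ on a cell is at most $\min\{2\omega^\sharp,Ch(\nabla\omega)^\sharp\}$. It tends to zero in $L^2(0,T;L^{r'})$, because the conjugate exponent $r'$ is less than $s$. Since $f-[f]$ has zero mass on each cell, we may replace $f$ by $[f]$. The embedding $L^r\subset H^{-1}$ is compact. Hence $[f](t)\to\overline f(t)$ in $H^{-1}$ for a.e.\ $t$, and $[f]\to\overline f$ in $L^2(0,T;H^{-1})$. Finally, $\omega\rightharpoonup\overline\omega$ in $L^2(0,T;H^1)$.
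\end{proof}

We also need the renormalisation theorem of DiPerna and Lions \cite{diperna_lions}. Let $z\in L^\infty(\Omega_T)$ be weakly continuous on $[0,T]$, let $u\in L^2(0,T;H^1)$, and assume that $\partial_tz+\dv(zu)=e\in L^1(\Omega_T)$. Then, for $\beta\in C^1$ and $t\leq T$,
\begin{equation}\label{eq:DL}
\int_\T\beta(z(t))\,dx=\int_\T\beta(z(0))\,dx+\int_0^t\!\!\int_\T\Big(\big(\beta(z)-z\beta'(z)\big)\dv u+\beta'(z)e\Big)dx\,dt' .
\end{equation}

\section{The material point scheme: solvability and basic estimates}\label{sec:scheme}

\subsection{Definition of the scheme and energy inequality}

The time step $\tau$ and the number of particles $N$ are functions of $h$ such that
\begin{itemize}
\item[(J1)] $1/h$ and $1/\tau$ are integers, and $h\to0$;
\item[(J2)] $\tau\leq h^{2d+4}$;
\item[(J3)] $N\geq h^{-3d-5}\tau^{-2}$.
\end{itemize}
Each particle has mass $m=1/N$. At the time $t_n=n\tau$ it has a position $x_i^n$, a velocity $v_i^n$, a volume $V_i^n$ and a density $R_i^n=m/V_i^n$. Let $y_1,y_2,\ldots$ be independent random points with law $\rho_0\,dx$. We start from
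\begin{equation}\label{eq:init}
x_i^0=y_i,\qquad v_i^0=u_0(y_i),\qquad R_i^0=\rho_0(y_i),\qquad i=1,\ldots,N .
\end{equation}
A time step has two stages. First we find the grid velocity $u^n\in\Vh$ such that
\begin{equation}\label{eq:grid}
m\sum_i\big(u^n(x_i^n)-v_i^n\big)\cdot\phi(x_i^n)+\tau\,\mathfrak a(u^n,\phi)=\tau\sum_iV_i^n(R_i^n)^\gamma\dv\phi(x_i^n)\qquad\text{for all }\phi\in\Vh .
\end{equation}
By \eqref{eq:coercive}, this is a positive definite linear system. Then we update the particles:
\begin{equation}\label{eq:update}
v_i^{n+1}=u^n(x_i^n),\qquad x_i^{n+1}=x_i^n+\tau v_i^{n+1},\qquad V_i^{n+1}=V_i^n\det\big(I+\tau\nabla u^n(x_i^n)\big).
\end{equation}
The discrete energy is
\[
E^n=\frac m2\sum_i|v_i^n|^2+\frac1{\gamma-1}\sum_iV_i^n(R_i^n)^\gamma .
\]
Almost surely $0<\rho_0(y_i)<\infty$ for all $i$, and by the strong law of large numbers
\begin{equation}\label{eq:slln}
E^0\to E_0,\qquad m\sum_i\delta_{y_i}\rightharpoonup\rho_0,\qquad m\sum_iv_i^0\delta_{y_i}\rightharpoonup\rho_0u_0,\qquad\sum_iV_i^0(R_i^0)^\gamma\delta_{y_i}\rightharpoonup\rho_0^\gamma .
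\end{equation}
We work on this event, and $h$ is always small enough; in particular $E^0\leq E_0+1$. We fix $T\in\mathbb N$. Constants $C,c>0$ may depend on $d,\gamma,\A,E_0,T$, on Lebesgue exponents and on test functions, but not on $h$. Those in the next lemma do not depend on $T$.

\begin{lem}[Energy inequality]\label{lem:energy}
For small $h$ the scheme is defined for all $n$, the volumes are positive, and
\begin{equation}\label{eq:energy}
E^{n+1}+(1-Ch)\,\tau\,\mathfrak a(u^n,u^n)\leq E^n .
\end{equation}
Moreover, $g^n=1+\|\nabla u^n\|_2$ satisfies
\begin{equation}\label{eq:crude}
\tau g^n\leq Ch^{d+2},\qquad\|u^n\|_{W^{1,\infty}}+h\|u^n\|_{W^{2,\infty}}\leq Ch^{-d/2}g^n .
\end{equation}
\end{lem}

\begin{proof}
Assume that $V_i^n>0$ for all $i$ and that $E^n\leq E_0+1$. Taking $\phi=u^n$ in \eqref{eq:grid}, we get
\begin{equation}\label{eq:kinetic}
\frac m2\sum_i\big(|v_i^{n+1}|^2-|v_i^n|^2\big)+\tau\,\mathfrak a(u^n,u^n)\leq\tau\sum_iV_i^n(R_i^n)^\gamma\dv u^n(x_i^n).
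\end{equation}
By Lemma \ref{lem:splines}(a), the right-hand side is at most $C\tau h^{-d/2}\|\nabla u^n\|_2$. Hence $\tau(g^n)^2\leq C$, and (J2) gives the first bound in \eqref{eq:crude}. Constant test functions give
\begin{equation}\label{eq:mean}
\Big|m\sum_iu^n(x_i^n)\Big|=\Big|m\sum_iv_i^n\Big|\leq C .
\end{equation}
Thus $\|u^n\|_\infty\leq C+C\|\nabla u^n\|_\infty$, and the second bound follows from Lemma \ref{lem:splines}(a).

In particular $\tau\|\nabla u^n\|_\infty$ is small, so that $V_i^{n+1}>0$. Since $V_iR_i^\gamma=m^\gamma V_i^{1-\gamma}$, a Taylor expansion of the determinant gives
\[
V_i^{n+1}(R_i^{n+1})^\gamma\leq V_i^n(R_i^n)^\gamma\Big(1-(\gamma-1)\tau\dv u^n(x_i^n)+C\tau^2h^{-d}\|\nabla u^n\|_2^2\Big).
\]
We sum over $i$, divide by $\gamma-1$ and add \eqref{eq:kinetic}. As $\tau h^{-d}\leq h$, we obtain \eqref{eq:energy}. In particular $E^{n+1}\leq E^n$, which closes the induction.
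\end{proof}

\subsection{Exact transport identities}

For $t\in[t_n,t_{n+1})$ we set $u_h(t)=u^n$ and $g(t)=g^n$. By \eqref{eq:crude}, the map $Y_t(x)=x+(t-t_n)u^n(x)$ is a diffeomorphism of $\T$. We define
\[
w(t)=u^n\circ Y_t^{-1},\qquad x_i(t)=Y_t(x_i^n),\qquad V_i(t)=V_i^n\det\nabla Y_t(x_i^n),\qquad R_i(t)=m/V_i(t),
\]
and $D_t=\partial_t+w\cdot\nabla$. The functions $x_i$ and $V_i$ are continuous, and $w(t,x_i(t))=v_i^{n+1}$. By Liouville's formula, \eqref{eq:idea} holds on each time step. Lemma \ref{lem:energy} gives
\begin{equation}\label{eq:w}
\int_0^Tg^2\,dt\leq C,\qquad\|w-u_h\|_{W^{1,\infty}}\leq C\tau\|u_h\|_{W^{2,\infty}}\|u_h\|_{W^{1,\infty}}\leq Chg .
\end{equation}
The next identity is the counterpart of \cite[Lemma 3.3]{DIS}.

\begin{lem}[Renormalisation at the particle level]\label{lem:exact}
For $\varphi\in C^1((0,\infty))$, the measure $\mu_\varphi=\sum_iV_i\varphi(R_i)\delta_{x_i}$ satisfies
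\[
\partial_t\mu_\varphi+\dv(w\mu_\varphi)=-(\dv w)\sum_iV_i\big(R_i\varphi'(R_i)-\varphi(R_i)\big)\delta_{x_i}.
\]
In particular, the mass $\mu=m\sum_i\delta_{x_i}$ and the pressure $\Pi=\sum_iV_iR_i^\gamma\delta_{x_i}$ satisfy
\begin{equation}\label{eq:exact}
\partial_t\mu+\dv(w\mu)=0,\qquad\partial_t\Pi+\dv(w\Pi)=-(\gamma-1)\Pi\dv w .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:idea} we have $\dot R_i=-R_i\dv w(x_i)$. It is enough to differentiate $\sum_iV_i\varphi(R_i)\zeta(x_i)$ in time for $\zeta\in C^1(\T)$.
\end{proof}

During one time step the volumes change by a factor $1+O(h^2)$. Therefore \eqref{eq:energy} implies, for all $t$,
\begin{equation}\label{eq:energy_t}
\frac12\int|w|^2d\mu(t)+\frac{\Pi(t)(\T)}{\gamma-1}+\int_0^t\mathfrak a(u_h,u_h)\,dt'\leq E^0+Ch .
\end{equation}

\begin{prop}[Momentum balance]\label{prop:momentum}
Let $\phi\in W^{1,1}(0,T;\Vh)$ and $n_T=T/\tau$. Then
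\begin{multline*}
\int_0^T\Big(\int w\cdot D_t\phi\,d\mu+\int\dv\phi\,d\Pi-\mathfrak a(u_h,\phi)\Big)dt\\
=m\sum_iv_i^{n_T}\cdot\phi(T,x_i^{n_T})-m\sum_iv_i^0\cdot\phi(0,x_i^0)+\mathcal E,
\end{multline*}
where $|\mathcal E|\leq Ch\int_0^T(\|\phi\|_{H^1}+\|\partial_t\phi\|_2)\,dt$.
\end{prop}

\begin{proof}
Let $\mathcal F(t)=\int\dv\phi\,d\Pi-\mathfrak a(u_h,\phi)$. We have
\[
\int_{t_n}^{t_{n+1}}\!\!\int w\cdot D_t\phi\,d\mu\,dt=m\sum_iv_i^{n+1}\cdot\big(\phi(t_{n+1},x_i^{n+1})-\phi(t_n,x_i^n)\big).
\]
Summing by parts and using \eqref{eq:grid}, we find the identity with $\mathcal E=\sum_{n<n_T}\int_{t_n}^{t_{n+1}}(\mathcal F(t)-\mathcal F(t_n))\,dt$. Inside a time step, \eqref{eq:exact}, \eqref{eq:crude} and Lemma \ref{lem:splines}(a) give
\[
|\mathcal F'|\leq Cg\|\nabla\partial_t\phi\|_\infty+C\|w\|_{W^{1,\infty}}\|\phi\|_{W^{2,\infty}}\leq Ch^{-d-1}g\,\big(\|\phi\|_{H^1}+\|\partial_t\phi\|_2\big).
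\]
Since $\tau g\leq Ch^{d+2}$, the bound on $\mathcal E$ follows.
\end{proof}

\section{Estimates in the many-particle regime}\label{sec:many}

\subsection{The volumes do not overfill the cells}

In one dimension the volumes can be taken to be the lengths of disjoint intervals, as in \cite{DIS}. Here they are just numbers attached to points, and nothing so far relates the densities $R_i$ to the grid density $[\mu]$. The next proposition provides this relation. Apart from \eqref{eq:slln}, it is the only place where the random sampling and (J3) are used.

\begin{prop}\label{prop:jensen}
Almost surely, for every $T\in\mathbb N$ and all small $h$,
\begin{equation}\label{eq:volume}
\sum_{i:\,x_i(t)\in K}\frac m{\max\{R_i(t),h\}}\leq(1+Ch)h^d\qquad\text{for all }t<T\text{ and all cells }K .
\end{equation}
Consequently,
\begin{equation}\label{eq:jensen}
[\mu]^\gamma\leq(1+Ch)\big([\Pi]+h\big)\qquad\text{on }[0,T)\times\T .
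\end{equation}
\end{prop}

\begin{proof}
The velocities $u^n$ depend on the points $y_i$. We therefore prove a law of large numbers which is uniform over all possible velocities.

\smallskip\noindent
\underline{Step 1 -- A finite family of flows.}
Let $\mathcal U$ be the ball of radius $h$ in $\Vh^{n_T}$, for the norm $\max_n\|U^n\|_{W^{2,\infty}}$. By \eqref{eq:crude}, the sequence $(\tau u^n)_{n<n_T}$ belongs to $\mathcal U$. For $U\in\mathcal U$ we define the diffeomorphisms and the Jacobians
\[
X_U^n=(\mathrm{id}+U^{n-1})\circ\cdots\circ(\mathrm{id}+U^0),\qquad J_U^n=\det\nabla X_U^n .
\]
Let $\delta=2^{-n_T}h^2$. The space $\Vh^{n_T}$ has dimension $dh^{-d}n_T$. Hence $\mathcal U$ contains a deterministic $\delta$-net $\mathcal U'$ with
\[
\log\#\mathcal U'\leq dh^{-d}n_T\log(3h/\delta)\leq Ch^{-d}\tau^{-2}.
\]
Let $U,U'\in\mathcal U$ be at distance at most $\delta$, and let $\epsilon_n=\|X_U^n-X_{U'}^n\|_\infty$. Then $\epsilon_0=0$ and $\epsilon_{n+1}\leq2\epsilon_n+\delta$. It follows that
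\begin{equation}\label{eq:net}
\epsilon_n\leq2^n\delta\leq h^2,\qquad\|\log J_U^n-\log J_{U'}^n\|_\infty\leq C\sum_{k<n}(\epsilon_k+\delta)\leq Ch^2 .
\end{equation}

\smallskip\noindent
\underline{Step 2 -- Concentration.}
Fix $U'\in\mathcal U'$, $n<n_T$ and a cell $K$. Let $K^+$ be the closed $2h^2$-neighbourhood of $K$, and set
\[
f(y)=\mathbf 1_{K^+}\big(X_{U'}^n(y)\big)\min\Big\{\frac{J_{U'}^n(y)}{\rho_0(y)},\frac1h\Big\}.
\]
Then $0\leq f\leq1/h$, and a change of variables gives $\int f\rho_0\,dy\leq|K^+|\leq(1+Ch)h^d$. By Hoeffding's inequality \cite{hoeffding} and (J3), the bound
\begin{equation}\label{eq:hoeffding}
m\sum_{i=1}^Nf(y_i)\leq|K^+|+h^{d+1}
\end{equation}
fails with probability at most $\exp(-2Nh^{2d+4})\leq\exp(-2h^{-d-1}\tau^{-2})$. There are at most $\exp(Ch^{-d}\tau^{-2})$ triples $(U',n,K)$. By the Borel--Cantelli lemma, almost surely \eqref{eq:hoeffding} holds for all triples once $h$ is small.

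\smallskip\noindent
\underline{Step 3 -- Conclusion.}
Choose $U'\in\mathcal U'$ within distance $\delta$ of $U=(\tau u^n)_n$. We have $x_i^n=X_U^n(y_i)$ and $1/R_i^n=J_U^n(y_i)/\rho_0(y_i)$. For $t\in[t_n,t_{n+1})$, \eqref{eq:crude} and \eqref{eq:net} give
\[
|x_i(t)-X_{U'}^n(y_i)|\leq2h^2,\qquad\frac1{R_i(t)}\leq(1+Ch^2)\frac{J_{U'}^n(y_i)}{\rho_0(y_i)} .
\]
Thus \eqref{eq:volume} follows from \eqref{eq:hoeffding}.

By \eqref{eq:volume}, the particles in $K$ with $R_i\leq h$ have total mass at most $(1+Ch)h^{d+1}$. The other particles in $K$ have total volume at most $(1+Ch)h^d$. By H\"older's inequality, their mass $\sum V_iR_i$ is at most $\Pi(K)^{1/\gamma}((1+Ch)h^d)^{1-1/\gamma}$. Hence $[\mu]\leq(1+Ch)([\Pi]^{1/\gamma}+h)$, and \eqref{eq:jensen} follows from $(z+h)^\gamma\leq(1+h)^{\gamma-1}(z^\gamma+h)$.
\end{proof}

From now on we fix a realisation of the points $y_i$ for which \eqref{eq:slln} and Proposition \ref{prop:jensen} hold.

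\begin{cor}\label{cor:bounds}
For $t<T$ we have
\[
\|[\mu]\|_\gamma\leq C,\qquad\|u_h\|_{H^1}+\|w^\sharp\|_s+\|(\nabla w)^\sharp\|_2\leq Cg .
\]
\end{cor}

\begin{proof}
The first bound follows from \eqref{eq:jensen} and \eqref{eq:energy_t}. Let $\hat u^n$ be the mean of $u^n$. By \eqref{eq:mean}, \eqref{eq:sharp} and the Sobolev--Poincar\'e inequality,
\[
|\hat u^n|\leq C+\int|u^n-\hat u^n|\,d\mu(t_n)\leq C+C\|u^n-\hat u^n\|_s\leq Cg^n .
\]
Hence $\|u_h\|_{H^1}\leq Cg$. The bounds on $w$ follow from Lemma \ref{lem:splines}(a) and \eqref{eq:w}.
\end{proof}

\subsection{The pressure smoothed by the Morse potential}

We define
\[
P=W_h\ast\Pi,\qquad Q=W_{2h}\ast\Pi,\qquad G(t,x)=\sup_{y\in\R^d}e^{-\theta|x-y|/(8h)}|\nabla w(t,y)| .
\]
The last one is a maximal function of Peetre type. Each of $P$, $Q$ and $G$ varies by at most a constant factor on a cell, and \eqref{eq:morse} gives
\begin{equation}\label{eq:compare}
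[\Pi]+\sigma_h\Pi\leq CP,\qquad P\leq CQ,\qquad Q\leq CW_{2h}\ast[\Pi],\qquad\|Q\|_1\leq C .
\end{equation}
Moreover $G(x)^2\leq Ch^{-d}\int_{\R^d}e^{-\theta|x-y|/(4h)}(\nabla w)^\sharp(y)^2\,dy$, so that
\begin{equation}\label{eq:G}
(\nabla w)^\sharp\leq CG,\qquad\|G\|_2\leq Cg .
\end{equation}

\begin{lem}[Transport of the smoothed pressure]\label{lem:DtP}
Almost everywhere in $\Omega_T$,
\begin{equation}\label{eq:DtP}
|D_tP|\leq C\,G\,P^{1-\theta/2}Q^{\theta/2}.
\end{equation}
For each $i$ and a.e.\ $t$, the same bound at the point $(t,x_i(t))$ holds for $\frac d{dt}P(t,x_i(t))$.
\end{lem}

\begin{proof}
Let $x=x(t)$ be an integral curve of $w$. The functions $t\mapsto W_h(x(t)-x_j(t))$ are Lipschitz. By \eqref{eq:exact} and \eqref{eq:morse},
\[
\Big|\frac d{dt}P(t,x(t))\Big|\leq\int_{\R^d}W_h(x-y)\Big(\frac{|w(x)-w(y)|}h+(\gamma-1)|\dv w(y)|\Big)d\Pi(y).
\]
Put $z=|x-y|/h$. On the segment from $x$ to $y$ we have $|\nabla w|\leq e^{\theta z/8}G(x)$. Hence the integrand is at most
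\[
CG(x)h^{-d}(1+z)e^{-z+\theta z/8}\leq CG(x)h^{-d}e^{-(1-\theta/4)z}\leq CG(x)\,W_h(x-y)^{1-\theta/2}\,W_{2h}(x-y)^{\theta/2}.
\]
H\"older's inequality with respect to $\Pi$ concludes the proof.
\end{proof}

\begin{prop}[Higher integrability]\label{prop:integrability}
The functions $[\Pi]$, $P$ and $Q$ are bounded in $L^{1+\theta}(\Omega_T)$.
\end{prop}

\begin{proof}
We adapt the argument of \cite{lions}, with $b=P^\theta$ in place of a power of the density. By \eqref{eq:compare}--\eqref{eq:DtP},
\[
\partial_tb+\dv(bw)=e,\qquad|e|\leq CGQ^\theta,\qquad\|b\|_{1/\theta}+\|Q^\theta\|_{1/\theta}\leq C .
\]
Define $q$ and $r$ by $1/q=\theta+1/s$ and $1/r=\theta+1/2$. Then $\|bw\|_q+\|e\|_r\leq Cg$. By \eqref{eq:exponents} we have $q\geq2$, $r>1$, $W^{1,r}\subset L^q$ and $W^{1,1/\theta}\subset L^\infty$. Lemma \ref{lem:splines} shows that $\phi=\Bh b$ satisfies
\[
\|\phi\|_\infty+\|\nabla\phi\|_{1/\theta}\leq C,\qquad\|\partial_t\phi\|_q+\|(D_t\phi)^\sharp\|_q\leq Cg .
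\]
We use $\phi$ in Proposition \ref{prop:momentum}. The right-hand side and the viscous term are bounded. Since $1/\gamma+1/s+1/q\leq1$,
\[
\Big|\int w\cdot D_t\phi\,d\mu\Big|\leq\|[\mu]\|_\gamma\|w^\sharp\|_s\|(D_t\phi)^\sharp\|_q\leq Cg^2 .
\]
Therefore $\iint\dv\phi\,d\Pi\,dt\leq C$. As $\dv\phi=\sigma_hb-\int b\,dx$ and $\sigma_h$ is symmetric, we get $\iint b\,\sigma_h\Pi\,dx\,dt\leq C$. By \eqref{eq:sigma} and \eqref{eq:compare}, $b\,\sigma_h\Pi\geq c[\Pi]^{1+\theta}$. The bounds on $P$ and $Q$ follow from \eqref{eq:compare}.
\end{proof}

\section{The joint many-particle / vanishing-mesh limit}\label{sec:joint}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $\A$ be constant and symmetric. Assume \eqref{eq:coercive}, \eqref{eq:gamma}, \eqref{eq:data} and (J1)--(J3). Then the following holds with probability one. For small $h$, the scheme \eqref{eq:init}--\eqref{eq:update} is defined for all times. Every sequence $h\to0$ has a subsequence along which, for all $T>0$,
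\begin{gather*}
[\mu]\to\rho\ \text{ strongly in }L^\gamma(\Omega_T),\qquad u_h\rightharpoonup u\ \text{ weakly in }L^2(0,T;H^1),\\
\mu\to\rho,\qquad w\mu\to\rho u,\qquad\Pi\to\rho^\gamma\qquad\text{in }\mathcal D'(\Omega_T),
\end{gather*}
where $(\rho,u)$ is a global weak solution in the sense of Definition \ref{def:weak}. Moreover, $\rho\in L^{\gamma(1+\theta)}(\Omega_T)$.
\end{thm}

\begin{cor}[Existence for arbitrary anisotropy]\label{cor:existence}
Let $\gamma$ satisfy \eqref{eq:gamma}, and let $\A$ be any constant symmetric tensor satisfying \eqref{eq:coercive}. Then \eqref{eq:NS} has a global weak solution for all initial data satisfying \eqref{eq:data}.
\end{cor}

Since $\gamma(1+\theta)\geq2$, these solutions also satisfy the continuity equation in the renormalised sense of \cite{diperna_lions}. The proof of the theorem goes as follows.
\begin{itemize}
\item We pass to the limit in the equations, with a pressure $\pb\geq\rho^\gamma$ which remains to be identified.
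\item We show that inertia does not act on rapidly oscillating test functions.
\item Test functions built with $\Bh$ show that the Young measure of the pressure has a finite second moment.
\item Test functions built with $\Lh$ then give a one-sided equation for a truncated pressure.
\item Removing the truncation, we obtain $\int\pb^{1/\gamma}dx\leq\int\rho\,dx$, which forces $\pb=\rho^\gamma$.
\end{itemize}
We keep $T$ fixed and extract subsequences without relabelling them.

\subsection{The limit equations}

\begin{lem}\label{lem:limits}
Along a subsequence, $u_h\rightharpoonup u$ in $L^2(0,T;H^1)$, $[\Pi]\rightharpoonup\pb$ in $L^{1+\theta}(\Omega_T)$, and $\mu(t)\rightharpoonup\rho(t)$ for all $t$. Against test functions in $C^\infty([0,T]\times\T)$,
\begin{equation}\label{eq:convective}
w\mu\to\rho u,\qquad(w\otimes w)\mu\to\rho u\otimes u .
\end{equation}
The relations \eqref{eq:weak_mass}--\eqref{eq:weak_energy} hold on $[0,T)$ with $\pb$ in place of $\rho^\gamma$, and
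\begin{equation}\label{eq:lower}
\rho^\gamma\leq\pb,\qquad\int_\T\rho(t)\,dx=1 .
\end{equation}
\end{lem}

\begin{proof}
The first two limits follow from Corollary \ref{cor:bounds} and Proposition \ref{prop:integrability}. By \eqref{eq:w}, $w$ also tends to $u$. The curves $\mu(t)$ are equicontinuous in $\mathcal D'(\T)$ by \eqref{eq:exact} and \eqref{eq:energy_t}, so a subsequence converges for all $t$. Lemma \ref{lem:product} with $r=\gamma$ gives $w\mu\to\rho u$.

Let $\Phi=\Phi(x)$ be smooth. The function $t\mapsto\int w\cdot I_h\Phi\,d\mu$ has a bounded derivative inside each time step. By \eqref{eq:grid}, its jump at $t_n$ is at most $C\tau g^n$. Its increment between $t$ and $t'$ is therefore at most $C(|t-t'|+\tau)^{1/2}$, and it differs from $\int w\cdot\Phi\,d\mu$ by $O(h)$. Hence a subsequence of $(w\mu)(t)$ converges in $\mathcal D'(\T)$ for all $t$. Moreover, $[|w|\mu]\leq[\mu]^{1/2}[|w|^2\mu]^{1/2}$ is bounded in $L^r(\T)$ for $r=2\gamma/(\gamma+1)$, whose conjugate exponent is $q_0<s$. Lemma \ref{lem:product} gives the second limit in \eqref{eq:convective}.

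We now use \eqref{eq:slln} and pass to the limit in the first equation of \eqref{eq:exact}, in Proposition \ref{prop:momentum} with $\phi=I_h\Phi$, and in \eqref{eq:energy_t} multiplied by a nonnegative test function of $t$. In the last step we use that $\mathfrak a$ is weakly lower semicontinuous. Finally, \eqref{eq:jensen} and the convexity of $z^\gamma$ give $\rho^\gamma\leq\pb$.
\end{proof}

\subsection{Oscillating test functions}

\begin{defn}\label{def:admissible}
A sequence of weakly continuous curves of signed measures $f(t)$, $t\in[0,T]$, is \emph{admissible} if $\|f(t)\|_{h,\infty}$ is uniformly bounded and
\[
\partial_tf=\dv F+e,\qquad\text{with }\ \|F\|_{h,s}+\|e\|_{h,r_0}\ \text{ bounded in }L^2(0,T).
\]
\end{defn}

An admissible sequence is equicontinuous in $\mathcal D'(\T)$. Hence a subsequence converges for every $t$ to a bounded function $\overline f(t)$. The limit solves an equation of the same form, with $\overline F\in L^2(0,T;L^s)$ and $\overline e\in L^2(0,T;L^{r_0})$. It follows that, for smooth $\zeta$, the sequence $\zeta(f-\overline f)$ is admissible and tends to zero for every $t$.

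The next proposition replaces the effective viscous flux identity of \cite{lions}.

\begin{prop}\label{prop:flux}
Let $f$ be admissible, with $f(t)\to0$ in $\mathcal D'(\T)$ for every $t$. Let $\psi=\Bh f$ or $\psi=\Lh f$. Then
\begin{equation}\label{eq:null}
\begin{gathered}
\psi\text{ is bounded in }L^\infty(0,T;W^{1,q})\text{ for all }q<\infty,\qquad\partial_t\psi\text{ is bounded in }L^2(0,T;L^{q_0}),\\
\|\psi(t)\|_\infty\to0\ \text{ for every }t,
\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:flux}
\Pi\dv\psi-\A\nabla u_h:\nabla\psi\to0\qquad\text{in }\mathcal D'(\Omega_T).
\end{equation}
\end{prop}

\begin{proof}
The two bounds in \eqref{eq:null} follow from Lemma \ref{lem:splines}(c) and \eqref{eq:embeddings}. Since $[f](t)\to0$ in $H^{-1}$, the same lemma gives $\|\psi(t)\|_2\to0$. The convergence is uniform in $x$ by the bound in $W^{1,q}$ with $q>d$.

Let $\zeta\in C_c^\infty(\Omega_T)$ and $\phi=\psi^\zeta$. By Lemma \ref{lem:splines}(b), $\phi$ also satisfies \eqref{eq:null}. We claim that
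\begin{equation}\label{eq:inertia}
\iint w\cdot D_t\phi\,d\mu\,dt\to0 .
\end{equation}
Since $q_0<s$, the sequence $(D_t\phi)^\sharp$ is bounded in $L^2(0,T;L^{q_0})$. As $1/\gamma+2/q_0=1$, \eqref{eq:sharp} gives $\iint|D_t\phi|^2d\mu\,dt\leq C$. Let $\Phi$ be a smooth field. An integration by parts along the particle paths gives
\[
\Big|\iint\Phi\cdot D_t\phi\,d\mu\,dt\Big|=\Big|\iint\phi\cdot D_t\Phi\,d\mu\,dt\Big|\leq C_\Phi\int_0^T\|\phi\|_\infty\,dt\to0 .
\]
Therefore, by the Cauchy--Schwarz inequality and \eqref{eq:convective},
\[
\limsup_{h\to0}\Big|\iint w\cdot D_t\phi\,d\mu\,dt\Big|^2\leq C\lim_{h\to0}\iint|w-\Phi|^2d\mu\,dt=C\iint\rho|u-\Phi|^2dx\,dt,
\]
with $C$ independent of $\Phi$. Letting $\Phi\to u$ in $L^2(0,T;H^1)$, we obtain \eqref{eq:inertia}.

Proposition \ref{prop:momentum} now gives $\iint\dv\phi\,d\Pi\,dt-\int_0^T\mathfrak a(u_h,\phi)\,dt\to0$. By Lemma \ref{lem:splines}(b) and \eqref{eq:null}, $(\nabla\phi-\zeta\nabla\psi)^\sharp\to0$ in $L^q(\Omega_T)$ for all $q<\infty$. Since $[\Pi]$ is bounded in $L^{1+\theta}(\Omega_T)$ and $\nabla u_h$ in $L^2(\Omega_T)$, \eqref{eq:flux} follows.
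\end{proof}

\subsection{The second moment of the pressure}

Define $H(t)\in L^2(\T)$ by
\[
\int_\T Hf\,dx=\mathfrak a(u_h,\Bh f)\qquad\text{for all }f\in L^2(\T).
\]
By Lemma \ref{lem:splines}(c), $\|H\|_2\leq Cg$. We pass to a subsequence along which $([\Pi],P,Q,G,H)$ generates a Young measure. Then
\begin{equation}\label{eq:young}
\Y{[\Pi]}=\pb,\qquad\Y{G^2}+\Y{H^2}\in L^1(\Omega_T).
\end{equation}

\begin{prop}\label{prop:second}
Almost everywhere in $\Omega_T$,
\begin{equation}\label{eq:second}
\Y{Q^2}\leq C\big(\pb^2+\Y{H^2}\big).
\end{equation}
\end{prop}

\begin{proof}
Fix $k\in\mathbb N$ and let $b=kP/(k+P)$. By Lemma \ref{lem:DtP},
\[
0\leq b\leq k,\qquad|\partial_tb+\dv(bw)|\leq C_kG(1+Q^{\theta/2}).
\]
The $L^{r_0}$ norm of the right-hand side is at most $C_kg$, so $b$ is admissible. Let $\zeta\in C_c^\infty(\Omega_T)$, $f=\zeta(b-\overline b)$ and $\psi=\Bh f$. We test \eqref{eq:flux} with a function of $t$ equal to one on the support of $\zeta$. Since $\dv\psi=\sigma_hf-\int f\,dx$ and $\int f(t)\,dx\to0$ for every $t$, we obtain
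\[
\iint\zeta\,(b-\overline b)\,(\sigma_h\Pi-H)\,dx\,dt\to0 .
\]
The functions $\sigma_h\Pi$ converge to $\pb$ weakly in $L^{1+\theta}(\Omega_T)$. Hence
\begin{equation}\label{eq:covariance}
\overline{b\,\sigma_h\Pi}=\Y b\pb+\Y{bH}-\Y b\Y H\leq\Y{b^2}^{1/2}\Big(\pb+2\Y{H^2}^{1/2}\Big).
\end{equation}
The function $F_k(z)=kz^2/(k+z)$ is increasing and convex on $[0,\infty)$, and $F_k(\lambda z)\leq\lambda^2F_k(z)$ for $\lambda\geq1$. By \eqref{eq:compare}, \eqref{eq:sigma} and Jensen's inequality,
\[
b^2\leq F_k(P)\leq CF_k(Q),\qquad F_k(Q)\leq CW_{2h}\ast F_k([\Pi])\leq CW_{2h}\ast(b\,\sigma_h\Pi),
\]
with constants independent of $k$. All these sequences are equi-integrable, and convolution with $W_{2h}$ does not change weak limits. Thus \eqref{eq:covariance} gives
\[
\Y{F_k(Q)}\leq C\Y{F_k(Q)}^{1/2}\Big(\pb+\Y{H^2}^{1/2}\Big).
\]
Since $\Y{F_k(Q)}\leq k\Y Q$ is finite a.e., we get $\Y{F_k(Q)}\leq C(\pb^2+\Y{H^2})$. We conclude by monotone convergence as $k\to\infty$.
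\end{proof}

The right-hand side of \eqref{eq:second} is finite almost everywhere, but it need not be integrable. This is why the next argument has to be local in $(t,x)$.

\subsection{Identification of the pressure}

For $M\in\mathbb N$ we truncate the particle pressure by means of its Morse average:
\[
\Pi_M=\frac M{M+P}\,\Pi .
\]
In this subsection, constants without a subscript do not depend on $M$. Since $P$ varies by a bounded factor on each cell, \eqref{eq:compare} gives
\begin{equation}\label{eq:PiM}
c\,\frac{M[\Pi]}{M+P}\leq[\Pi_M]\leq CM,\qquad0\leq[\Pi-\Pi_M]\leq\frac{CP^2}{M+P}.
\end{equation}
By \eqref{eq:exact} and Lemma \ref{lem:DtP}, applied along the particle paths,
\begin{equation}\label{eq:PiM_eq}
\partial_t\Pi_M+\dv(w\Pi_M)=-(\gamma-1)\Pi_M\dv w+e_M,\qquad[|e_M|]\leq CG\,\frac{MP^{2-\theta/2}Q^{\theta/2}}{(M+P)^2}.
\end{equation}
The last expression is at most $CMGQ^{\theta/2}$, which is bounded in $L^2(0,T;L^{r_0})$. Hence $\Pi_M$ is admissible for each $M$. Along a diagonal subsequence, $\Pi_M(t)\rightharpoonup\pb_M(t)$ for all $M$ and all $t$. By \eqref{eq:PiM} and \eqref{eq:slln},
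\begin{equation}\label{eq:pM}
0\leq\pb_M\leq CM,\qquad\pb_M(0)\leq\rho_0^\gamma,\qquad\pb_M\to\pb\ \text{ a.e.\ as }M\to\infty .
\end{equation}
The errors caused by the truncation will be controlled by
\[
\eta_M=\Y{(Q^2+G^2)\frac P{M+P}} .
\]

\begin{lem}\label{lem:eta}
For every $\Lambda>0$, the integral of $\eta_M$ over the set $\{\pb_M\leq\Lambda\}\subset\Omega_T$ tends to zero as $M\to\infty$.
\end{lem}

\begin{proof}
By \eqref{eq:young} and \eqref{eq:second}, $\Y{Q^2+G^2}$ is finite a.e. Hence $\eta_M\to0$ a.e. The Cauchy--Schwarz inequality, \eqref{eq:PiM} and \eqref{eq:second} give
\[
\pb^2\leq\Y{\frac{M[\Pi]}{M+P}}\Y{[\Pi]\Big(1+\frac PM\Big)}\leq C\,\pb_M\Big(\pb+\frac{\pb^2+\Y{H^2}}M\Big).
\]
If $M\geq2C\Lambda$, it follows that $\pb^2\leq C(\Lambda^2+\Y{H^2})$ on $\{\pb_M\leq\Lambda\}$. Using \eqref{eq:second} again, we get $\eta_M\leq C(\Lambda^2+\Y{H^2}+\Y{G^2})$ on this set. The last function is integrable, and dominated convergence applies.
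\end{proof}

\begin{prop}[One-sided equation for the pressure]\label{prop:subsolution}
There are functions $\mathcal R_M\in L^1(\Omega_T)$ such that
\begin{equation}\label{eq:subsolution}
\partial_t\pb_M+\dv(\pb_Mu)+(\gamma-1)\pb_M\dv u=\mathcal R_M,\qquad\mathcal R_M\leq C\eta_M\ \text{ a.e.}
\end{equation}
\end{prop}

\begin{proof}
Fix $M$, and let $f=\Pi_M-\pb_M$ and $\psi=\Lh f$. Proposition \ref{prop:flux} applies to this pair. We pass to a further subsequence along which all the weak limits below exist, and along which $(\nabla\psi)^\sharp$ generates a Young measure jointly with $([\Pi],P,Q,G,H)$. This changes neither $\pb_M$ nor $\eta_M$. All these weak limits are functions, by the first paragraph of Subsection \ref{subsec:weak}.

\smallskip\noindent
\underline{Step 1 -- Localisation of \eqref{eq:Lh}.}
Let $\omega$ be either $u_h$ or $\psi$, and let $\zeta\in C_c^\infty(\Omega_T)$. We take $\phi=\omega^\zeta$ in \eqref{eq:Lh} and integrate in time. By Lemma \ref{lem:splines}(b), we may replace $\nabla\omega^\zeta$ by $\zeta\nabla\omega+\omega\otimes\nabla\zeta$, with an error $O(h)$. Both $f(t)$ and $\nabla\psi(t)$ tend to zero in $\mathcal D'(\T)$ for every $t$. Hence the terms containing $\omega\otimes\nabla\zeta$ vanish in the limit, by Lemma \ref{lem:product}. We obtain $\overline{\A\nabla\psi:\nabla\omega}=\overline{f\dv\omega}$, that is,
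\begin{equation}\label{eq:local}
\overline{\A\nabla\psi:\nabla u_h}=\overline{\Pi_M\dv u_h}-\pb_M\dv u,\qquad\overline{\A\nabla\psi:\nabla\psi}=\overline{\Pi_M\dv\psi}.
\end{equation}
Applying \eqref{eq:coercive} to $\zeta\psi$, and using that $\psi\to0$ in $L^2(\Omega_T)$, we also get
\begin{equation}\label{eq:garding}
\overline{\A\nabla\psi:\nabla\psi}\geq\nu\,\overline{|\nabla\psi|^2}\geq c\Y{\big((\nabla\psi)^\sharp\big)^2}.
\end{equation}
The last inequality follows from Lemma \ref{lem:splines}(a), applied on each cell.

\smallskip\noindent
\underline{Step 2 -- The sign of the correlation.}
We combine \eqref{eq:local}, the symmetry of $\A$, and \eqref{eq:flux}:
\[
\overline{\Pi_M\dv u_h}-\pb_M\dv u=\overline{\Pi\dv\psi}=\overline{\A\nabla\psi:\nabla\psi}+\overline{(\Pi-\Pi_M)\dv\psi}.
\]
The sequence $P(\nabla\psi)^\sharp$ is equi-integrable, by Proposition \ref{prop:integrability} and \eqref{eq:null}. By \eqref{eq:PiM}, the last term is therefore bounded in absolute value by $C\Y{P^2(M+P)^{-1}(\nabla\psi)^\sharp}$. Young's inequality and \eqref{eq:garding} give
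\begin{equation}\label{eq:sign}
\overline{\Pi_M\dv u_h}-\pb_M\dv u\geq-C\Y{\frac{P^4}{(M+P)^2}}\geq-C\eta_M .
\end{equation}

\smallskip\noindent
\underline{Step 3 -- The limit in \eqref{eq:PiM_eq}.}
Lemma \ref{lem:product} gives $w\Pi_M\to\pb_Mu$. By \eqref{eq:w}, we may replace $\dv w$ by $\dv u_h$. Hence the equation in \eqref{eq:subsolution} holds with
\[
\mathcal R_M=-(\gamma-1)\big(\overline{\Pi_M\dv u_h}-\pb_M\dv u\big)+\overline{e_M}.
\]
The upper bound for $[|e_M|]$ in \eqref{eq:PiM_eq} is equi-integrable, so its weak limit is given by the Young measure. It is also pointwise at most $CGQP/(M+P)$. Thus $|\overline{e_M}|\leq C\eta_M$. Together with \eqref{eq:sign}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $k\in\mathbb N$, choose $\chi_k\in C_c((0,\infty))$ with $0\leq\chi_k\leq1$ and $\chi_k=1$ on $[1/k,k]$. Set
\[
\beta_k(z)=\int_0^{z^{1/\gamma}}\chi_k(y)\,dy,\qquad\alpha_k(z)=\beta_k(z)-\gamma z\beta_k'(z)=\int_0^{z^{1/\gamma}}\big(\chi_k(y)-\chi_k(z^{1/\gamma})\big)dy .
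\]
The function $\beta_k$ is of class $C^1$, and $\beta_k'$ is nonnegative with compact support. The function $\alpha_k$ is bounded and continuous. Both $\beta_k(z)$ and $|\alpha_k(z)|$ are at most $z^{1/\gamma}$. As $k\to\infty$, we have $\beta_k(z)\to z^{1/\gamma}$ and $\alpha_k(z)\to0$.

We apply \eqref{eq:DL} to \eqref{eq:subsolution}. Since $\beta_k(\pb_M(0))\leq\rho_0$ by \eqref{eq:pM}, we get
\[
\int_\T\beta_k(\pb_M(t))\,dx\leq1+\int_0^t\!\!\int_\T\alpha_k(\pb_M)\dv u\,dx\,dt'+C\iint\beta_k'(\pb_M)\,\eta_M\,dx\,dt' .
\]
As $M\to\infty$, the last term tends to zero by Lemma \ref{lem:eta}. Hence, for a.e.\ $t$ and all $k$,
\[
\int_\T\beta_k(\pb(t))\,dx\leq1+\int_0^t\!\!\int_\T\alpha_k(\pb)\dv u\,dx\,dt' .
\]
Since $\gamma(1+\theta)\geq2$, we have $\pb^{1/\gamma}\in L^2(\Omega_T)$. We let $k\to\infty$ by dominated convergence and find
\[
\int_\T\pb(t)^{1/\gamma}\,dx\leq1=\int_\T\rho(t)\,dx\qquad\text{for a.e.\ }t .
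\]
By \eqref{eq:lower}, this is only possible if $\pb=\rho^\gamma$. In particular $\rho\in L^{\gamma(1+\theta)}(\Omega_T)$, and Lemma \ref{lem:limits} gives \eqref{eq:weak_mass}--\eqref{eq:weak_energy} on $[0,T)$.

Next, \eqref{eq:jensen} gives $\limsup\iint[\mu]^\gamma\leq\iint\pb=\iint\rho^\gamma$. Since $[\mu]\rightharpoonup\rho$ in the uniformly convex space $L^\gamma(\Omega_T)$, the convergence is strong. A diagonal argument in $T\in\mathbb N$ completes the proof.
\end{proof}

Corollary \ref{cor:existence} follows by choosing any $\tau$ and $N$ which satisfy (J1)--(J3), and any realisation for which the conclusion of the theorem holds.

\appendix

\section{Estimates for the spline spaces}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:splines}]
For a grid function $c$, let $D_k^\pm c_a=\pm(c_{a\pm he_k}-c_a)/h$ and $\|c\|_q=(h^d\sum_a|c_a|^q)^{1/q}$, with the usual meaning for $q=\infty$. We recall three properties of B-splines \cite{deboor}. Their translates form a stable basis in every $L^q$. For $\ell\geq1$ they reproduce affine functions from the values at their centres. Finally,
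\begin{equation}\label{eq:Bprime}
B_\ell'(y)=B_{\ell-1}(y+\tfrac12)-B_{\ell-1}(y-\tfrac12).
\end{equation}
It follows that a field $\phi\in\Vh$ with coefficients $c$ satisfies
\begin{equation}\label{eq:coeff}
\|\phi\|_q\simeq\|c\|_q,\qquad\|\nabla\phi\|_q\simeq\|D^+c\|_q,\qquad\dv\phi=\sum_a\Big(\sum_jD_j^-c_a^j\Big)S_a,
\end{equation}
where the equivalences are uniform in $h$.

\smallskip\noindent
\underline{Proof of (a).}
On each cell, $\phi$ is a polynomial of bounded degree. The estimate follows by scaling from the equivalence of norms in finite dimension.

\smallskip\noindent
\underline{Proof of (b).}
The bound on $\Phi-I_h\Phi$ follows from Taylor's formula and the reproduction of affine functions. The bound on $\|\phi^\zeta\|_q$ follows from \eqref{eq:coeff}. The last estimate is a superapproximation property in the sense of \cite{nitsche_schatz}. On a cell $K_b$ we write
\[
\zeta\phi_j-(\phi^\zeta)_j=\sum_a\big(\zeta-\zeta(a^j)\big)(c_a^j-c_b^j)S_a^j+c_b^j\Big(\zeta-\sum_a\zeta(a^j)S_a^j\Big).
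\]
Only nodes with $|a-b|\leq Ch$ contribute. The gradient of the first sum is at most $Ch\|\zeta\|_{C^1}$ times the maximum of $|D^+c_a|$ over these nodes. The gradient of the second term is at most $Ch\|\zeta\|_{C^2}|c_b|$. We conclude by \eqref{eq:coeff}.

\smallskip\noindent
\underline{Proof of (c).}
Let $\Delta_h=\sum_jD_j^-D_j^+$. We define $\Bh f$ by its coefficients $c^j=\Delta_h^{-1}D_j^+f_a$, where the inverse is taken on grid functions of zero mean. Then $\sum_jD_j^-c_a^j=f_a-h^d\sum_bf_b$, and \eqref{eq:coeff} gives $\dv\Bh f=\sigma_hf-\int df$.

The matrix of the form $\mathfrak a$ in the basis $S_a^je_j$ is $h^{d-2}A$, where $A$ is a matrix-valued convolution on the lattice with a finite stencil independent of $h$. By \eqref{eq:Lh} and \eqref{eq:coeff}, the coefficients of $\Lh f$ are
\begin{equation}\label{eq:symbol}
c=-h^2A^{-1}D^+f_a .
\end{equation}
The same formula holds for $\Bh f$, with $A=-h^2\Delta_h$. In both cases the symbol $\widehat A(\xi)$ is a Hermitian trigonometric polynomial independent of $h$, and
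\[
C^{-1}|\xi|^2I\leq\widehat A(\xi)\leq C|\xi|^2I\qquad\text{for }\xi\in[-\pi,\pi]^d .
\]
For $\Lh$, this follows from \eqref{eq:coercive} and \eqref{eq:coeff} at the frequencies $\xi\in2\pi h\Z^d$. As $h$ varies these frequencies are dense, so the bound holds for all $\xi$. Consequently the periodic symbols
\[
\mathfrak m(\xi)=(e^{\pm i\xi_j}-1)(e^{\pm i\xi_k}-1)\widehat A(\xi)^{-1}
\]
satisfy $|\partial^\alpha\mathfrak m(\xi)|\leq C_\alpha|\xi|^{-|\alpha|}$ on $[-\pi,\pi]^d\setminus\{0\}$. We cut them off smoothly within distance $h$ of $2\pi\Z^d$. This preserves the bounds and does not change the values at the nonzero grid frequencies. By Mikhlin's theorem and de Leeuw's transference theorems \cite{grafakos,deleeuw}, the operators $h^2D_j^\pm D_k^\pm A^{-1}$ are bounded for the norm $\|\cdot\|_q$, $1<q<\infty$, uniformly in $h$.

For a measure $f$ we have $\|(f_a)_a\|_q\leq C\|f\|_{h,q}$. Together with \eqref{eq:symbol}, \eqref{eq:coeff} and Poincar\'e's inequality, this proves the first estimate. If $f=\dv F$, then \eqref{eq:Bprime} shows that $f_a=\sum_kD_k^-F_a^k$. Here $F_a^k$ is an average of the component $F_k$ against a B-spline, and $\|(F_a^k)_a\|_q\leq C\|F\|_{h,q}$. This proves the second estimate.

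For the third one, note that $\mathcal T$ vanishes on constants. Up to a constant, $[f]=\dv F'$ with $\|F'\|_2\leq C\|[f]\|_{H^{-1}}$. Moreover, moving mass along segments inside each cell, we can write $f-[f]=\dv F''$ with $|F''|(K)\leq Ch|f|(K)$ for all cells $K$. It remains to apply the second estimate to $F'+F''$.
\end{proof}

\end{document}
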